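\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{col}[defi]{Corollary}
\newtheorem{rmk}[defi]{Remark}
\newtheorem{example}[defi]{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\bB}{\bar B}
\newcommand{\tD}{\widetilde D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\dd}{\mathbf d}
\newcommand{\mm}{\mathbf m}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\title{Nonlinear stability of tokamaks and screw pinches in ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

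\begin{abstract}
Magnetic confinement devices are designed with the linear energy principle. We prove that a large aspect ratio tokamak with magnetic shear, safety factor above one and moderately peaked pressure is stable for the nonlinear ideal compressible MHD equations. No symmetry is imposed on the perturbation. The estimate is in the energy norm and is uniform over the whole life of the solution. It follows from a stability criterion for general equilibria with nested magnetic surfaces, built on the mutual helicities of the surfaces. For a sheared screw pinch we show that the linear conditions of Suydam and Newcomb, in strict form, already make the equilibrium a strict energy minimizer among all deformations with small radial displacement, however large their gradients are.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Formulation of the problem in Eulerian coordinates}

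We consider an inviscid, perfectly conducting plasma which fills a solid torus $\Omega$ bounded by a perfectly conducting wall. Here $\Omega$ is a smooth domain in $\mathbb R^3$ or a periodic cylinder. The density $\rho$, velocity $u$ and magnetic field $B$ satisfy
\begin{equation}\label{mhd}
\begin{cases}
\partial_t\rho+\nabla\cdot(\rho u)=0&\text{in }\Omega,\\
\rho(\partial_tu+u\cdot\nabla u)+\nabla p=(\nabla\times B)\times B&\text{in }\Omega,\\
\partial_tB=\nabla\times(u\times B),\quad\nabla\cdot B=0&\text{in }\Omega,\\
u\cdot n=B\cdot n=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
with $p=A\rho^\gamma$ and $\gamma>1$. For positive density, classical solutions exist locally in time \cite{YM,Secchi}. They conserve the energy
\[
E=\int_\Omega\Big(\tfrac12\rho|u|^2+e(\rho)+\tfrac12|B|^2\Big)dx,\qquad e(\rho)=\frac{A\rho^\gamma}{\gamma-1}.
\]
We ask whether a static solution in which the field confines a nonconstant pressure can be stable for the nonlinear system \eqref{mhd}.

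\subsection{Background}

Bian, Guo and Tice \cite{BGT1,BGT2} proved that the $z$-pinch, whose field is purely azimuthal, is always linearly unstable. Bian \cite{Bian} recently passed from linear to nonlinear instability for analytic plasma columns. The classical remedy is to add an axial field, which gives the screw pinch, and to close the column into a torus, which gives the tokamak. The stability of these configurations is decided in practice by the energy principle \cite{BFKK} and the criteria of Suydam \cite{Suydam}, Newcomb \cite{Newcomb} and Mercier \cite{Mercier}. All of these concern the linearized equations.

Much less is known about nonlinear stability. Arnold's energy--Casimir method treats symmetric equilibria under perturbations which share the symmetry; see \cite{HMRW,AMP}. In three dimensions, conservation of the total helicity protects the minimizers of Woltjer \cite{Woltjer}, but these have constant pressure. For a confined plasma, positivity of the second variation does not by itself give a local minimum of the energy. The second variation controls no derivative of the normal displacement across the field, and the energy does not stop thin flux tubes from travelling across the whole plasma. Indeed, the flux tube calculations in \cite{HCBW,CCFZP} indicate that some linearly stable equilibria can lower their energy by such eruptions. To our knowledge, no equilibrium with nested toroidal surfaces in $\mathbb R^3$ and nonconstant pressure was known to be nonlinearly stable under unrestricted perturbations.

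Several of our tools are classical. The description of equilibria as critical points with frozen-in surfaces is due to Kruskal and Kulsrud \cite{KK}. Helicities weighted by flux functions were used by Bhattacharjee and Dewar \cite{BD}. The square which we complete is a finite amplitude analogue of the one behind sufficient conditions for linear stability such as \cite{LRS}. The combination of a Weierstrass condition with a positive second variation is the usual route to strong local minimizers; see \cite{GM}.

\section{Steady states and main results}

\subsection{The MHD system in Lagrangian form}

Let $\cV$ be the space of divergence free fields in $L^2(\Omega)$ which are tangent to $\partial\Omega$. A \emph{label} of $B\in\cV$ is a measurable function $\chi:\Omega\to[0,1]$ such that $f(\chi)B\in\cV$ for every smooth $f$. This is the weak form of $B\cdot\nabla\chi=0$. A \emph{deformation} is a bi-Lipschitz homeomorphism $X$ of $\overline\Omega$ which is isotopic to the identity. It carries $(\rho_0,B_0,\chi_0)$ to the state defined by
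\begin{equation}\label{frozen}
\rho\circ X=\frac{\rho_0}{\det DX},\qquad B\circ X=\frac{DX\,B_0}{\det DX},\qquad\chi\circ X=\chi_0 .
\end{equation}
If $\chi_0$ is a label of $B_0$, then $\chi$ is a label of $B$.

\begin{defi}
A \emph{motion} on $[0,t_*)$, $t_*\le\infty$, is a triple $(\rho,u,B)$ with $\rho\ge0$, $B\in C([0,t_*);\cV)$ and $E(t)\le E(0)<\infty$, such that $(\rho,B)(t)$ is the image of $(\rho,B)(0)$ under a deformation $X_t$. We require that $X_0$ is the identity, that $X_t(x)$ is continuous in $(t,x)$, and that the bi-Lipschitz constants are locally bounded in $t$.
\end{defi}

Every classical solution of \eqref{mhd} is a motion, with $X_t$ the flow of $u$. So is every classical solution of the viscous, non-resistive system with a no-slip wall. A label of $B(0)$ is transported by \eqref{frozen}, and $\chi(t)$ is then continuous in $L^2$. None of our constants depends on the Lipschitz constants of $X_t$.

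\subsection{The equilibria}

\emph{Flux coordinates} are smooth oriented coordinates $(w,z)\in\{|w|\le1\}\times\mathbb R/2\pi L\mathbb Z$ on $\overline\Omega$. We write $w=w_1+iw_2=\sqrt s\,e^{i\theta}$, and define the components of a field $V$ by
\begin{equation}\label{components}
V=\tfrac12\big(V^s\,\nabla\theta\times\nabla z+V^\theta\,\nabla z\times\nabla s+V^z\,\nabla s\times\nabla\theta\big).
\end{equation}

\begin{defi}
A \emph{sheared equilibrium} is a smooth solution of $(\nabla\times\bB)\times\bB=\nabla p$ such that, in some flux coordinates, $p=p(s)\ge0$, the components of $\bB$ are $(0,B^\theta(s),B^z(s))$, and
\begin{equation}\label{shear}
B^z(0)\ne0,\qquad B^z\partial_sB^\theta-B^\theta\partial_sB^z\neq0\quad\text{on }[0,1].
\end{equation}
Its density is $\bar\rho(s)=(p(s)/A)^{1/\gamma}$ and its safety factor is $q=B^z/(LB^\theta)$.
\end{defi}

{\bf 1. The screw pinch.} Here $\Omega=\{r<1\}\times\mathbb R/2\pi L\mathbb Z$, $s=r^2$ and $\bB=B_\theta(r)e_\theta+B_z(r)e_z$. Thus $B^\theta=B_\theta/r$ and $B^z=B_z$, and force balance reads $\frac{d}{dr}(p+\frac12|\bB|^2)=-B_\theta^2/r$.

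{\bf 2. The tokamak.} Give $\{x_1^2+x_2^2<1\}\times\mathbb R/2\pi L\mathbb Z$ the metric
\[
dx_1^2+dx_2^2+R^2dz^2,\qquad R=1+\eps x_1 .
\]
For $\eps=1/L<1$ this is the round torus in $\mathbb R^3$ with radii $1$ and $L$. For $\eps=0$ it is the cylinder. Let $p(\psi)$ and $g(\psi)$ be smooth, with $p\ge0$ for $\psi\ge0$. Suppose that $\psi(x_1,x_2)$ solves the Grad--Shafranov equation
\begin{equation}\label{GS}
-\Delta\psi+\frac\eps R\,\partial_1\psi=j:=R^2p_\psi+g_\psi\quad\text{in the unit disc},\qquad\psi=0\quad\text{on its boundary}.
\end{equation}
Then for every large constant $b$ the field
\begin{equation}\label{tok}
\bB=F\nabla z+\nabla\psi\times\nabla z,\qquad F=\sqrt{b^2+2g(\psi)},
\end{equation}
is an equilibrium with pressure $p(\psi)$.

\begin{defi}
Let $\psi_0=\psi_0(s)$, $s=x_1^2+x_2^2$, be a smooth solution of \eqref{GS} with $\eps=0$, and put $\omega=-2\partial_s\psi_0$. The profile $(p,g,\psi_0)$ is \emph{admissible} if $\omega>0$ and $\omega'\ne0$ on $[0,1]$, and $-\Delta-(p+g)''(\psi_0)$ is invertible under Dirichlet conditions. We write
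\[
\omega_0=\omega(0),\qquad\beta_0=\frac{p_\psi(\psi_0(0))}{2\omega_0}.
\]
\end{defi}

The number $\beta_0$ is the poloidal beta on the magnetic axis. It is positive when the pressure is peaked there. By the implicit function theorem, $\psi_0$ continues to a locally unique smooth family of solutions $\psi_\eps$ of \eqref{GS}. The \emph{tokamak with parameters $(L,b)$} is the equilibrium \eqref{tok} with $\eps=1/L$ and $\psi=\psi_\eps$. We shall see that it is sheared for large $L$ and $b$, with $q=(1+o(1))\,b/(L\omega)$.

\subsection{Main results}

Let $e(\rho|\tilde\rho)=e(\rho)-e(\tilde\rho)-e'(\tilde\rho)(\rho-\tilde\rho)\geq0$. We measure the distance from a sheared equilibrium by
\[
\mm^2=\int_\Omega\big(|B-\bB|^2+|\chi-s|^2\big)dx,\qquad
\dd^2=\mm^2+\int_\Omega\big(\rho|u|^2+e(\rho|\bar\rho(\chi))\big)dx .
\]
The equilibrium is \emph{nonlinearly stable} if there are $\delta,C>0$ such that, for every motion and every label of $B(0)$,
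\begin{equation}\label{stable}
\dd(0)\le\delta\quad\Longrightarrow\quad\sup_{0\le t<t_*}\dd(t)\le C\,\dd(0).
\end{equation}

\begin{thm}\label{thm-tok}
Let $(p,g,\psi_0)$ be admissible, let $q_*>1$, and assume that
\begin{equation}\label{beta}
0<\beta_0<\tfrac12\big(1-q_*^{-2}\big).
\end{equation}
There is $L_0$ such that the tokamak with parameters $(L,b)$ is nonlinearly stable whenever $L\ge L_0$ and $b\ge q_*L\max\omega$.
\end{thm}

A perturbed field generally has islands and chaotic field lines. The next statement covers such data, and does not mention labels.

\begin{col}\label{cor-kam}
There is a universal integer $N_0$ with the following property. Consider a nonlinearly stable sheared equilibrium, for instance one from Theorem \ref{thm-tok}. For every $\delta_1>0$ there is $\delta_0>0$ such that every motion with
\[
\|\rho(0)-\bar\rho\|_{L^\gamma}+\|\sqrt\rho\,u(0)\|_{L^2}+\|B(0)-\bB\|_{C^{N_0}}\le\delta_0
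\]
satisfies $\|\rho(t)-\bar\rho\|_{L^\gamma}+\|\sqrt\rho\,u(t)\|_{L^2}+\|B(t)-\bB\|_{L^2}\le\delta_1$ for all $t\in[0,t_*)$.
\end{col}

Theorem \ref{thm-tok} comes from a criterion which needs no symmetry. A \emph{displacement} is a smooth field $\xi$ with compact support in $\{0<s<1\}$. We put $Q=\nabla\times(\xi\times\bB)$, $\eta=-\xi\cdot\nabla s$ and
\[
\delta W(\xi)=\frac12\int_\Omega\Big(|Q|^2+(\nabla\times\bB)\cdot(\xi\times Q)+(\xi\cdot\nabla p)\,\nabla\cdot\xi\Big)dx .
\]
This is the plasma energy of \cite{BFKK,BGT1} without the nonnegative term $\gamma p|\nabla\cdot\xi|^2$, as in \cite{Newcomb}. The \emph{strict energy principle} is the inequality
\begin{equation}\label{EP}
\delta W(\xi)\ge c\,\big(\|Q\|_{L^2}^2+\|\eta\|_{L^2}^2\big)\quad\text{for some $c>0$ and all displacements}.
\end{equation}

\begin{defi}
A \emph{calibration} is a smooth vector field $H(x,\sigma)$ on $\overline\Omega\times[0,1]$ such that
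\begin{equation}\label{cal}
H(x,s(x))=\bB(x),\qquad\nabla_x\times H(x,\sigma)=K(\sigma,s(x))\,\bB(x)
\end{equation}
for a smooth \emph{symmetric} function $K$. Its \emph{excess} is
\[
D(x,\sigma)=p(s(x))-p(\sigma)+\tfrac12|\bB(x)|^2-\tfrac12|H(x,\sigma)|^2 .
\]
\end{defi}

The curl of the first identity in \eqref{cal} is $\nabla\times\bB=K\bB+\nabla s\times H_\sigma$. Crossing with $\bB$ gives $p_s=-\bB\cdot H_\sigma$. Hence $D$ and $D_\sigma$ vanish on $\sigma=s(x)$, and
\[
D=(\sigma-s)^2\,\tD\quad\text{with $\tD$ smooth}.
\]

\begin{thm}\label{thm-general}
A sheared equilibrium which satisfies \eqref{EP} and has a calibration with $\tD>0$ on $\overline\Omega\times[0,1]$ is nonlinearly stable.
\end{thm}

For the screw pinch, positivity of $\tD$ near $\sigma=s$ turns out to be Suydam's criterion, with the same constant.

\begin{thm}\label{thm-pinch}
1) Consider a sheared screw pinch with $B_\theta/r>0$ on $[0,1]$. Assume that \eqref{EP} holds on each Fourier mode in $(\theta,z)$, with a constant that may depend on the mode, and that
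\begin{equation}\label{suydam}
\frac1r\frac{dp}{dr}+\frac{B_z^2}{8q^2}\Big(\frac{dq}{dr}\Big)^2>0\quad\text{for }0\le r\le1 .
\end{equation}
Then there is $d_0>0$ such that \eqref{stable} holds for all motions and labels with $|\chi(t)-s|\le d_0$. Moreover, $(\bar\rho,\bB)$ is the unique minimizer of the potential energy among its images under deformations with $|s\circ X-s|\le d_0$.

2) Let $(p,g,\psi_0)$ be admissible with $\beta_0<0$, let $\eps=0$, and fix $L$. For all large $b$ the screw pinch \eqref{tok} is nonlinearly stable, with no restriction on $\chi(t)$.
\end{thm}

\begin{example}
Take $\omega=1-s/4$ and $p=p_1+\psi/2$ with $p_1\ge0$, and define $g$ by $p_\psi+g_\psi=2-s$. Then $(p+g)''=2/\omega\le8/3$ is below the first Dirichlet eigenvalue of the disc, so the profile is admissible. Here $\beta_0=1/4$, and \eqref{beta} holds with $q_*=3/2$. For $b=3L/2$ the safety factor rises from about $3/2$ on the axis to about $2$ on the wall.
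\end{example}

\begin{rmk}
For small $\beta_0$, Theorem \ref{thm-tok} reaches the linear threshold: a large aspect ratio circular tokamak with peaked pressure violates Mercier's criterion when $q<1$ on the axis \cite{Mercier,SY}. Likewise, a straight pinch with $\beta_0>0$ violates Suydam's criterion near the axis. We do not claim that the upper bound in \eqref{beta} is optimal. It restricts the pressure gradient only at the axis.
\end{rmk}

\begin{rmk}
As usual for stability theorems based on conserved quantities, \eqref{stable} holds as long as the motion exists. We do not prove global regularity. The pressure may vanish on the wall, but we do not treat a vacuum layer between plasma and wall.
\end{rmk}

The proof rests on the identity in Lemma \ref{lem-identity}. Since $K$ is symmetric, $\int B\cdot H(x,\chi)\,dx$ is conserved up to a quadratic error which is weakly continuous. Subtracting it from the energy leaves the integrand $\frac12|B-H|^2+D$, which contains no derivative of the deformation. A compactness argument in Section 3 then reduces the weakly continuous error to the linear theory. Sections 4 and 5 construct calibrations for the screw pinch and the tokamak. In the tokamak the shear makes $\tD$ positive away from the axis. On the axis the sign is decided at order $\eps^2$, by the magnetic well.

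\section{A variational problem with frozen-in constraints}

\subsection{Invariants and the energy identity}

Every $V\in\cV$ has a vector potential $\mathcal A[V]\in H^1(\Omega)$ which depends linearly and boundedly on $V$ \cite[Theorem 3.12]{ABDG}. Since $V\cdot n=0$, its trace on the wall is a closed $1$-form. We subtract a multiple of $\nabla z$ so that the period of this form in the $z$ direction vanishes. This fixes $\mathcal A[V]$ up to a gradient. For example, we may take
\begin{equation}\label{potential}
\mathcal A[f(s)\bB]=\frac12\Big(\int_0^sfB^z\Big)\nabla\theta+\frac12\Big(\int_s^1fB^\theta\Big)\nabla z .
\end{equation}
The mutual helicity of $V,W\in\cV$ is
\[
\cH(V,W)=\int_\Omega\mathcal A[V]\cdot W\,dx .
\]
It is symmetric. Indeed, the boundary term in Green's formula is the integral of the wedge product of two closed forms, both cohomologous to multiples of $d\theta$. By Rellich's theorem, $\cH(V_n,W_n)\to\cH(V,W)$ whenever $V_n\rightharpoonup V$ and $W_n\rightharpoonup W$ in $\cV$.

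Formula \eqref{frozen} transports $B$ as a $2$-form. Transport by a deformation commutes with the exterior derivative and preserves periods, so it takes normalized potentials to normalized potentials. Hence $\cH$ is invariant when both fields are transported. The flux $\int V\cdot\nabla z\,dx$ is invariant as well, since $z\circ X-z$ is a single-valued Lipschitz function. Therefore, for all smooth $f$ and $\tilde f$,
\begin{equation}\label{invariants}
\int_\Omega f(\chi)B\cdot\nabla z\,dx\qquad\text{and}\qquad\cH\big(f(\chi)B,\tilde f(\chi)B\big)
\end{equation}
are unchanged by deformations.

Fix a calibration. Extend $K$ to a smooth symmetric periodic function and expand it in a real trigonometric basis,
\[
K(\sigma,s)=\sum c_{ij}\phi_i(\sigma)\phi_j(s).
\]
The coefficients are symmetric and rapidly decreasing. For a field $B$ with label $\chi$, put $\Delta_f=f(\chi)B-f(s)\bB\in\cV$ and
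\[
\cM(B,\chi)=\int_\Omega\Big(\tfrac12|B-H(x,\chi)|^2+D(x,\chi)\Big)dx-\frac12\sum c_{ij}\cH(\Delta_{\phi_i},\Delta_{\phi_j}).
\]
Since $\|\Delta_f\|_{L^2}\le C\|f\|_{C^1}\mm$, the series converges and $|\cM|\le C\mm^2$.

\begin{lem}\label{lem-identity}
The difference $\int_\Omega\big(\frac12|B|^2-p(\chi)\big)dx-\cM(B,\chi)$ is unchanged by deformations. Consequently, along a motion,
\begin{equation}\label{energy}
E(t)=\int_\Omega\Big(\tfrac12\rho|u|^2+e(\rho|\bar\rho(\chi))\Big)dx+\cM(B,\chi)+\text{constant}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{cal}, the field $H(x,\sigma)-\sum c_{ij}\phi_i(\sigma)\mathcal A[\phi_j(s)\bB]$ is curl free in $x$. It therefore equals $\Upsilon(\sigma)\nabla z+\nabla_xS(x,\sigma)$ with $\Upsilon$ and $S$ smooth. Expanding $S$ in the $\phi_i(\sigma)$ and using $\phi_i(\chi)B\in\cV$, we get $\int B\cdot(\nabla_xS)(x,\chi)\,dx=0$. Thus
\[
\int_\Omega B\cdot H(x,\chi)\,dx=\int_\Omega\Upsilon(\chi)B\cdot\nabla z\,dx+\sum c_{ij}\cH\big(\phi_i(\chi)B,\phi_j(s)\bB\big).
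\]
By the symmetry of $c_{ij}$ and $\cH$, the last sum equals
\[
\frac12\sum c_{ij}\Big[\cH\big(\phi_i(\chi)B,\phi_j(\chi)B\big)+\cH\big(\phi_i(s)\bB,\phi_j(s)\bB\big)-\cH(\Delta_{\phi_i},\Delta_{\phi_j})\Big].
\]
The first claim now follows from \eqref{invariants} and the pointwise identity
\[
\tfrac12|B|^2-p(\chi)=\tfrac12|B-H|^2+D+B\cdot H-p(s)-\tfrac12|\bB|^2 .
\]
For \eqref{energy}, write $e(\rho)=e(\rho|\bar\rho(\chi))-p(\chi)+\rho\,e'(\bar\rho(\chi))$. The integral of the last term is invariant by \eqref{frozen}.
\end{proof}

\subsection{The second variation}

For $(Q,\eta)\in L^2\times L^2$ put $Q_f=f(s)Q+f'(s)\eta\bB$. Let $\cX$ be the closed space of pairs such that, for all smooth $f$ and $\tilde f$,
\begin{equation}\label{constraints}
Q_f\in\cV,\qquad\int_\Omega Q_f\cdot\nabla z\,dx=0,\qquad\cH(Q_f,\tilde f(s)\bB)+\cH(f(s)\bB,Q_{\tilde f})=0 .
\end{equation}
On $\cX$ we define a bounded quadratic form, in which $H_\sigma$ and $\tD$ are evaluated at $\sigma=s(x)$:
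\[
\cQ(Q,\eta)=\int_\Omega\big(|Q-\eta H_\sigma|^2+2\tD\eta^2\big)dx-\sum c_{ij}\cH(Q_{\phi_i},Q_{\phi_j}).
\]

Transport $(\bB,s)$ by the flow of a displacement $\xi$ for time $t$. Then
\[
B=\bB+tQ+\tfrac{t^2}2\nabla\times(\xi\times Q)+O(t^3),\qquad p(\chi)=p-t\,\xi\cdot\nabla p+\tfrac{t^2}2(\xi\cdot\nabla)^2p+O(t^3).
\]
Differentiating \eqref{invariants} shows that the pair $(Q,\eta)$ of $\xi$ lies in $\cX$. Comparing the terms of order $t^2$ in Lemma \ref{lem-identity} gives $\cQ(Q,\eta)=2\delta W(\xi)$. Moreover $f(s)\,\xi\times\bB$ is a normalized potential of $Q_f$. Hence
\begin{equation}\label{dW}
2\delta W(\xi)=\cQ(Q,\eta)=\int_\Omega\Big(|Q-\eta H_\sigma|^2+2\tD\eta^2-K(s,s)\,(\xi\times\bB)\cdot Q\Big)dx .
\end{equation}
The next lemma shows that, thanks to the shear, no linearized constraint has been lost.

\begin{lem}\label{lem-density}
The pairs $(Q,\eta)$ of displacements are dense in $\cX$. This also holds within each Fourier mode.
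\end{lem}

\begin{proof}
The squared $L^2$ norm of $Q$ is equivalent to the integral, with respect to $ds\,d\theta\,dz$, of
\begin{equation}\label{norm0}
|Q|_0^2=\frac{|Q^s|^2}{4s}+s|Q^\theta|^2+|Q^z|^2 .
\end{equation}
Translations in $(\theta,z)$ are deformations which fix $(\bB,s)$, so they preserve $\cX$. It is therefore enough to treat one mode $e^{i(m\theta+kz)}$, with $m\in\mathbb Z$ and $k\in\mathbb Z/L$. Put $G=mB^\theta+kB^z$. The first condition in \eqref{constraints} gives
\begin{equation}\label{modes}
(Q^s)'+imQ^\theta+ikQ^z=0,\qquad Q^s(1)=0,\qquad Q^s=-iG\eta .
\end{equation}

{\bf Case I: $(m,k)\ne(0,0)$.} By \eqref{shear}, $G$ has finitely many zeros. Let $\zeta(s)$ vanish within distance $\delta$ of these zeros and of the endpoints, equal $1$ beyond distance $2\delta$, and satisfy $|\zeta'|\le C/\delta$. Multiply $(Q,\eta)$ by $\zeta$. Restore \eqref{modes} by adding $i\zeta'Q^s/m$ to the $\theta$ component, or $i\zeta'Q^s/k$ to the $z$ component if $m=0$.

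The added term tends to zero in norm as $\delta\to0$. Near a zero of $G$ we have $|\zeta'Q^s|\le C|\eta|$. Near $s=1$ we use Hardy's inequality. Near $s=0$ and for $m\ne0$ we have $s|\zeta'Q^s|^2\le C|Q^s|^2/s$. If $m=0$, then $Q^s\in H^1(0,1)$ vanishes at $0$, and Hardy's inequality applies again.

Now mollify $Q$ in $s$ and set $\eta=iQ^s/G$. The resulting field has a smooth potential in the same mode and with the same support, obtained by setting its $\theta$ component (or its $z$ component if $m=0$) equal to zero. Since $G\ne0$ on the support, we can subtract a gradient to make the potential orthogonal to $\bB$. It is then of the form $\xi\times\bB$, and \eqref{modes} gives $-\xi\cdot\nabla s=\eta$.

{\bf Case II: $(m,k)=(0,0)$.} Here $Q^s=0$. The flux condition reads $\int_0^1(fQ^z+f'\eta B^z)\,ds=0$ for all $f$. Thus $\eta B^z\in H_0^1(0,1)$, with derivative $Q^z$.

Next let $f$ vanish on some interval $[0,s_1]$, and choose $\tilde f$ supported in $[0,s_1)$ with $\int\tilde fB^z\neq0$. By \eqref{potential}, $\mathcal A[f\bB]$ is a constant multiple of $\nabla z$ on the support of $\tilde f$, so $\cH(f\bB,Q_{\tilde f})=0$. On the support of $f$, $\mathcal A[\tilde f\bB]$ is a nonzero constant multiple of $\nabla\theta$. The last condition in \eqref{constraints} thus becomes $\int_0^1(fQ^\theta+f'\eta B^\theta)\,ds=0$. Hence $(\eta B^\theta)'=Q^\theta$ and $\eta B^\theta$ vanishes at $s=1$.

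By \eqref{shear}, $\eta\in H_0^1(0,1)$. Approximate it in $H^1$ by $\eta_n\in C_c^\infty(0,1)$ and take $\xi_n=-\eta_n\partial_s$.
\end{proof}

\subsection{Nonlinear coercivity}

\begin{prop}\label{prop-coercive}
Let $0<d_0\le1$. Assume that $\cQ>0$ on $\cX\setminus\{0\}$, and that $\tD>0$ wherever $|\sigma-s(x)|\le d_0$. There is $c_0>0$ with the following property. Let $(B,\chi)$ be the image of a labelled field $(B_0,\chi_0)$ under a deformation, and let $\mm$ and $\mm_0$ be their distances from $(\bB,s)$. If $|\chi-s|\le d_0$, $\mm\le c_0$ and $\mm_0\le c_0\mm$, then
\[
\cM(B,\chi)\ge c_0\mm^2 .
\]
\end{prop}

\begin{proof}
Otherwise there is a sequence with $0<\mm_n\to0$, $\mm_{0,n}=o(\mm_n)$ and $\limsup\cM_n/\mm_n^2\le0$. After passing to a subsequence, $\chi_n\to s$ almost everywhere and
\[
(Q_n,\eta_n):=\mm_n^{-1}(B_n-\bB,\chi_n-s)\rightharpoonup(Q,\eta)\quad\text{in }L^2 .
\]
Multiplication by a bounded, almost everywhere convergent sequence preserves weak convergence. Hence
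\[
\frac{\Delta_{f,n}}{\mm_n}=f(\chi_n)Q_n+\frac{f(\chi_n)-f(s)}{\chi_n-s}\,\eta_n\bB\rightharpoonup Q_f .
\]
The invariants \eqref{invariants} of $(B_n,\chi_n)$ differ from those of $(\bB,s)$ by $O(\mm_{0,n})=o(\mm_n)$. Dividing by $\mm_n$ gives \eqref{constraints}, so $(Q,\eta)\in\cX$.

For the same reason,
\[
W_n:=\Big(\frac{B_n-H(x,\chi_n)}{\mm_n},\ \sqrt{2\tD(x,\chi_n)}\,\eta_n\Big)\rightharpoonup\Big(Q-\eta H_\sigma,\ \sqrt{2\tD}\,\eta\Big).
\]
The first entry of $W_n$ is $Q_n+O(|\eta_n|)$, and $\tD(x,\chi_n)$ is bounded below. Since $\|(Q_n,\eta_n)\|_{L^2}=1$, we get $\|W_n\|_{L^2}\ge c>0$. Now
\[
\frac{2\cM_n}{\mm_n^2}=\|W_n\|_{L^2}^2-\sum c_{ij}\cH\Big(\frac{\Delta_{\phi_i,n}}{\mm_n},\frac{\Delta_{\phi_j,n}}{\mm_n}\Big).
\]
The sum tends to $\sum c_{ij}\cH(Q_{\phi_i},Q_{\phi_j})$, by the weak continuity of $\cH$ and dominated convergence. Weak lower semicontinuity gives $\cQ(Q,\eta)\le0$, so $(Q,\eta)=0$. But then the sum tends to zero and $\liminf2\cM_n/\mm_n^2\ge c^2$, a contradiction.
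\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-general}]
By \eqref{EP}, \eqref{dW} and Lemma \ref{lem-density}, $\cQ>0$ on $\cX\setminus\{0\}$. So Proposition \ref{prop-coercive} applies with $d_0=1$. As long as $\mm(t)\le c_0$, we have
\[
\cM(t)\ge c_0\mm(t)^2-C\mm(0)^2 .
\]
This follows from the proposition if $\mm(0)\le c_0\mm(t)$, and from $|\cM|\le C\mm^2$ otherwise. With \eqref{energy} and $E(t)\le E(0)$ it gives $\dd(t)\le C\dd(0)$. If $C\dd(0)<c_0$, the continuous function $\mm(t)$ can never reach $c_0$.
\end{proof}

\subsection{Initial fields without magnetic surfaces}

We use Moser's twist theorem \cite{Moser}. Consider a smooth map $(\theta,s)\mapsto(\theta+2\pi\iota(s),s)$ near a circle $s=s_1$, where $\iota'(s_1)\ne0$ and $\iota(s_1)$ is badly approximable. The theorem provides a universal $N_0$ such that every sufficiently $C^{N_0}$-close map with the intersection property has an invariant curve $C^1$-close to this circle. The intersection property means that every nearby curve which winds once around the annulus meets its image.

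\begin{proof}[Proof of Corollary \ref{cor-kam}]
Fix $\delta>0$. By \eqref{shear} we can choose $0=s_0<s_1<\dots<s_{l+1}=1$, with gaps at most $\delta$, such that $B^z(s_i)\ne0$ and $1/q(s_i)$ is badly approximable for $1\le i\le l$. Near $s=s_i$, the return map of $B(0)$ to $\{z=0\}$ is a small $C^{N_0}$ perturbation of the twist map with $\iota=1/q$.

This map has the intersection property. By Stokes' theorem, a vector potential of $B(0)$ has the same circulation on a closed curve and on its image. If the two were disjoint, they would bound an annulus with nonzero flux.

For small $\delta_0$, the field $B(0)$ therefore has an invariant torus near each $\{s=s_i\}$. Let $\chi(0)=s_i$ between the tori with indices $i$ and $i+1$, counting the axis and the wall as those with indices $0$ and $l+1$. This function is invariant under the volume preserving flow of $B(0)$, so it is a label, and $|\chi(0)-s|\le2\delta$.

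The function $\bar\rho$ is continuous, and for bounded $\tilde\rho$ the integral $\int e(\rho|\tilde\rho)$ is small if and only if $\|\rho-\tilde\rho\|_{L^\gamma}$ is small. Thus $\dd(0)$ is as small as we wish if we choose first $\delta$ and then $\delta_0$. The corollary follows from \eqref{stable}.
\end{proof}

\section{Analysis of the screw pinch}

From now on we write $B$ for $\bB$. We shall twice use the following formula. Let $\Phi$ and $I$ be smooth functions on $[0,s_1]$ which vanish at $0$, with $\Phi(s)/s$ nowhere zero. Then
\begin{equation}\label{volterra}
\lambda=\frac1\Phi\Big(I-\frac1\Phi\int_0^sI\,d\Phi\Big)\quad\text{is smooth, and}\quad\int_0^\sigma\big(\lambda(\sigma)+\lambda(t)\big)\,d\Phi(t)=I(\sigma).
\end{equation}
Indeed, the derivative of $\Phi^{-1}\int_0^sI\,d\Phi$ is $\lambda\Phi'$.

\begin{prop}\label{prop-suydam}
A sheared screw pinch with $B_\theta/r>0$ which satisfies \eqref{suydam} has a calibration with $\tD>0$ on $\{\sigma=s(x)\}$.
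\end{prop}

\begin{proof}
For a symmetric $K$, let $H=H_\theta e_\theta+H_ze_z$ with
\[
rH_\theta=\int_0^rK(\sigma,t^2)B_z(t)\,t\,dt,\qquad H_z=B_z(\sqrt\sigma)-\int_{\sqrt\sigma}^rK(\sigma,t^2)B_\theta(t)\,dt .
\]
Put $\Phi(s)=\frac12\int_0^sB^z$ and $I(s)=rB_\theta$. Then $H$ is a calibration if and only if
\begin{equation}\label{axis}
\int_0^\sigma K(\sigma,t)\,d\Phi(t)=I(\sigma).
\end{equation}
Force balance gives
\[
\partial_rD=\frac{H_\theta^2-B_\theta^2}r-K\,(H_\theta B_z-H_zB_\theta).
\]
Let $\mathbb J=\nabla\times B$. On $\sigma=r^2$ we have $\partial_r(H_\theta-B_\theta)=KB_z-\mathbb J_z$ and $\partial_r(H_\theta B_z-H_zB_\theta)=K|B|^2-\mathbb J\cdot B$. Also $|B|^2\mathbb J_z=(\mathbb J\cdot B)B_z-p_rB_\theta$. Therefore, on $\sigma=r^2$,
\begin{equation}\label{Drr}
8r^2\tD=\partial_r^2D=\frac{2p_rB_\theta^2}{r|B|^2}-|B|^2(K-K_1)(K-K_2),\qquad K_1=\frac{\mathbb J\cdot B}{|B|^2},\quad K_2=\frac{2B_\theta B_z}{r|B|^2}.
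\end{equation}
Since $|B|^2(K_1-K_2)=-B_\theta B_zq_r/q$, the choice $K=K_*:=\frac12(K_1+K_2)$ turns the right side into
\[
\frac{2B_\theta^2}{|B|^2}\Big(\frac{p_r}r+\frac{B_z^2q_r^2}{8q^2}\Big)\ge cr^2 .
\]

It remains to reconcile this choice with \eqref{axis}. Near $s=0$ let $\lambda_0$ be given by \eqref{volterra}. At $s=0$ the functions $2\lambda_0$, $K_1$ and $K_2$ all equal $I'(0)/\Phi'(0)$. Hence, for any value of $K$ between $2\lambda_0$ and $K_*$, the second term on the right of \eqref{Drr} is $O(r^4)$. The first term is at least $cr^2$ near the axis, by \eqref{suydam} at $r=0$. So all these values give $\tD>0$ on some interval $0\le s\le2\delta$.

Let $\lambda$ interpolate between $\lambda_0$ on $[0,\delta]$ and $K_*/2$ on $[2\delta,1]$. The function $f=I-\lambda\Phi-\int_0^s\lambda\,d\Phi$ vanishes on $[0,\delta]$. Take $\zeta$ supported in $[0,\delta)$ with $\int\zeta\,d\Phi=1$. Then
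\[
K(\sigma,s)=\lambda(\sigma)+\lambda(s)+f(\sigma)\zeta(s)+\zeta(\sigma)f(s)
\]
satisfies \eqref{axis}, and $K(s,s)=2\lambda(s)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-pinch}, part 1)]
By continuity, $\tD>0$ for $|\sigma-s|\le d_0$ if $d_0$ is small. The form $\cQ$ is invariant under translations in $(\theta,z)$, so it is the sum of its values on the Fourier modes. By \eqref{dW} and Lemma \ref{lem-density} it is positive on $\cX\setminus\{0\}$. Thus Proposition \ref{prop-coercive} applies, and \eqref{stable} follows as in the proof of Theorem \ref{thm-general}. For the last assertion, decrease $d_0$. An image of the equilibrium has $\mm_0=0$, and if its potential energy is at most that of the equilibrium, then $\cM\le0$ by Lemma \ref{lem-identity}.

We claim that $\cM\le0$ forces $\mm\to0$ as $d_0\to0$. Take a sequence of such images with $\chi_n\to s$ uniformly. The fields $B_n$ are bounded in $L^2$, so along a subsequence $B_n\rightharpoonup B+Q$. Then $f(\chi_n)B_n\rightharpoonup f(s)(B+Q)$, and $(B+Q,s)$ has the same invariants \eqref{invariants} as $(B,s)$. As in Case II of Lemma \ref{lem-density}, using \eqref{potential} and the fact that $Q^s=0$, these invariants fix the toroidal and poloidal fluxes between any two surfaces. Hence the $(0,0)$ mode of $Q$ vanishes, and $\int B\cdot Q\,dx=0$. By Lemma \ref{lem-identity}, $\cM_n\le0$ gives $\limsup\|B_n\|_{L^2}\le\|B\|_{L^2}$. It follows that $Q=0$ and that $B_n\to B$ strongly, which proves the claim.

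For small $d_0$, Proposition \ref{prop-coercive} now gives $\mm=0$, and then \eqref{energy} gives $\rho=\bar\rho$.
\end{proof}

\section{Analysis of the tokamak}

We prove Theorem \ref{thm-tok} and part 2) of Theorem \ref{thm-pinch} together. Put
\[
\nu=b^{-2},\qquad\tau^2=\eps^2+\nu,\qquad\mu=\beta_0\omega_0^2\big[(1-2\beta_0)\eps^2-\omega_0^2\nu\big].
\]
In both theorems we may assume that $\tau$ is small, that $b\ge q_*L\max\omega$ with a fixed $q_*>1$, and that
\begin{equation}\label{mu}
\mu\ge c\tau^2 .
\end{equation}
For the tokamak, \eqref{mu} follows from \eqref{beta} and $\omega_0^2\nu\le\eps^2/q_*^2$. For the cylinder it follows from $\beta_0<0$. Constants in this section are independent of $L$ and $b$, and $o(1)$ refers to $\tau\to0$.

\subsection{Flux coordinates}

The function $\psi_\eps$ is even in $x_2$. Its only critical point is a nondegenerate maximum. The Morse lemma with parameters, continued along the regular level curves, gives coordinates $w$ on the closed disc in which $\psi_\eps$ is radial. We take them smooth in $\eps$, compatible with the reflection in $x_2$, and equal to $(x_1,x_2)$ for $\eps=0$.

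Let $\av\cdot$ denote the mean in $\theta$. Let $\partial_\theta^{-1}$ denote the primitive with zero mean; it is a weighted average of rotations, so it preserves smoothness on the disc. Write $R^{-1}dx_1\wedge dx_2=\varrho\,dw_1\wedge dw_2$. Replace $\theta$ by $\theta+\partial_\theta^{-1}(\varrho/\av\varrho-1)$, and then replace $s$ by the normalized measure of the enclosed region. This gives
\[
R^{-1}dx_1\wedge dx_2=\tfrac a2\,ds\wedge d\theta,\qquad a=1+O(\eps)\ \text{constant}.
\]
These are flux coordinates, with $B^\theta=-2\psi_s$ and $B^z=aF$. Since $B^\theta=\omega+O(\eps)$ and $\partial_sB^z=O(1/b)$, together with their derivatives, \eqref{shear} holds.

The coordinates are determined by the properties just listed and by $\theta=0$ on the outer equator. Hence they respect the symmetry $(x_1,x_2,\eps)\mapsto(-x_1,-x_2,-\eps)$ of \eqref{GS}, which becomes
\begin{equation}\label{parity}
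(w,\eps)\mapsto(-w,-\eps).
\end{equation}

The poloidal field is the $1$-form $\alpha=R^{-1}(\partial_2\psi\,dx_1-\partial_1\psi\,dx_2)$, and $d\alpha=\frac a2\,j\,ds\wedge d\theta$. Put $I(s)=\frac a2\int_0^s\av j$. Then $\alpha-I\,d\theta$ has zero circulation on every circle, so
\begin{equation}\label{S1}
\alpha=I\,d\theta+dS_0-S_1\,ds,\qquad\partial_\theta S_1=\tfrac a2\,p_\psi\big(R^2-\av{R^2}\big),
\end{equation}
where $S_0=\partial_\theta^{-1}(\alpha(\partial_\theta)-I)$. The function $S_1$ is smooth, because a smooth $1$-form on the disc which annihilates $\partial_\theta$ is a smooth multiple of $ds$. For $\eps=0$ we have $I=s\omega$ and $S_0=S_1=0$.

\subsection{Construction of the calibration}

Apply Lemma \ref{lem-kernel} of the Appendix to $\omega$, or to $-\omega$ with a change of sign if $\omega'>0$. It gives a smooth function $h(s,\sigma)$ such that $\kappa_0=2\partial_s(sh)$ is symmetric, $h(s,s)=\omega(s)$, and
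\begin{equation}\label{yT}
\frac{y\,T}{s-\sigma}\ge c(\sigma+s^2),\qquad\text{where}\quad y=h-\omega(s),\quad T=-\tfrac12y-sh_s .
\end{equation}
Let $\widehat F=F/b=(1+2\nu g)^{1/2}$. By \eqref{volterra} there is $\lambda(s)$, smooth in $(s,\eps,\nu)$ and zero for $\eps=\nu=0$, such that $\kappa=\kappa_0+\lambda(\sigma)+\lambda(s)$ satisfies
\begin{equation}\label{kappa}
\int_0^\sigma\Big(\kappa(\sigma,t)\widehat F(t)-\av j(t)\Big)dt=0\quad\text{for all }\sigma .
\end{equation}
Let $S_2$ be a linear function of $w$, to be chosen below. Define the $1$-form $H=H_{\rm pol}+(F(s)+Z/b)\,dz$ by
\begin{align*}
H_{\rm pol}&=\frac a2\Big(\int_0^s\kappa(\sigma,t)\widehat F(t)\,dt\Big)d\theta+d_x\big[S_0+(\sigma-s)S_1+\eps(\sigma-s)^2S_2\big],\\
Z&=\int_\sigma^s\Big(\kappa(\sigma,t)-\frac{g_\psi}{\widehat F}(t)\Big)\psi_s(t)\,dt .
\end{align*}
By \eqref{S1} and \eqref{kappa}, $H$ is a calibration with $K=\kappa/b$. Its excess is
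\begin{equation}\label{Dtok}
D=p(s)-p(\sigma)+\tfrac12\big(|\alpha|^2-|H_{\rm pol}|^2\big)-R^{-2}\big(\widehat FZ+\tfrac\nu2Z^2\big).
\end{equation}
The large parameter $b$ has cancelled. Thus $\tD$ is smooth in $(w,\sigma,\eps,\nu)$ up to $\eps=\nu=0$, and it is invariant under \eqref{parity}. Let $D_0$ and $\tD_0$ be the values at $\eps=\nu=0$.

\begin{lem}\label{lem-D0}
We have $\tD_0\ge c(\sigma+s^2)$. On $\sigma=s$ we have $2\tD_0=sh_\sigma h_s$.
\end{lem}

\begin{proof}
For $\eps=\nu=0$ we have $\alpha=s\omega\,d\theta$, $H_{\rm pol}=sh\,d\theta$, $\psi_s=-\omega/2$ and $\kappa_0-j=2\partial_s(sy)$. So
\[
D_0=\tfrac s2(\omega^2-h^2)+\int_\sigma^s\omega\,\partial_t(ty)\,dt=-\tfrac s2y^2-\int_\sigma^st\,\omega'y\,dt .
\]
Hence $\partial_sD_0=yT$. By \eqref{yT},
\[
D_0\ge c\int_\sigma^s(t-\sigma)(\sigma+t^2)\,dt\ge c'(s-\sigma)^2(\sigma+s^2).
\]
On the diagonal, $y_s=-h_\sigma$ and $T=-sh_s$, which gives the second claim.
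\end{proof}

On the axis $\tD_0$ vanishes, and we must compute the next order.

\begin{lem}\label{lem-axis}
At $w=0$, $\sigma=0$ we have $2\tD=\mu+o(\tau^2)$.
\end{lem}

\begin{proof}
The integrand in \eqref{kappa} is $O(\sigma)$ on $[0,\sigma]$, since it vanishes somewhere in this interval. Its integral against any smooth weight is therefore $O(\sigma^3)$. At $w=0$ this gives
\[
Z=-\int_0^\sigma\frac{\av{R^2}p_s}{\widehat F}\,dt+O(\sigma^3).
\]
There we also have $\alpha=0$ and $H_{\rm pol}=\sigma\,dS_1+O(\sigma^2)$. Inserting these in \eqref{Dtok}, we find at $w=0$, $\sigma=0$ that
\begin{equation}\label{well}
2\tD=p_s\,\partial_s\log\frac{\av{R^2}}{\widehat F}-\frac{\nu R^2p_s^2}{\widehat F^2}-|dS_1|^2 .
\end{equation}
To leading order, $p_\psi=2\beta_0\omega_0$, $p_s=-\beta_0\omega_0^2$ and $p_s+g_s=-\omega_0^2$ on the axis. The terms containing $\nu$ therefore contribute
\[
-\nu p_s(g_s+p_s)+o(\nu)=-\nu\beta_0\omega_0^4+o(\nu).
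\]
By \eqref{S1}, $dS_1=\eps p_\psi\,dw_2+O(\eps^2)$ on the axis, so $|dS_1|^2=4\eps^2\beta_0^2\omega_0^2+O(\eps^3)$.

It remains to find $\partial_s\av{R^2}$. Let $\tilde x$ be $x_1$ minus its value on the axis. On a level curve, $d\theta$ is proportional to $dl/(R|\nabla\psi|)$. The normal of a closed curve integrates to zero, so $\av{R\,\partial_1\psi}=0$. Expand this identity at the axis. The third derivatives of $\psi$ are $O(\eps)$ there, and $\partial_s\av{\tilde x^2}$ and $\partial_s\av{x_2^2}$ equal $\frac12+O(\eps)$. We get
\[
\partial_1^2\psi\;\partial_s\av{\tilde x}+\tfrac14\partial_1\Delta\psi+\tfrac\eps2\partial_1^2\psi=O(\eps^2).
\]
Here $\partial_1^2\psi=-\omega_0+O(\eps)$, and \eqref{GS} gives $\partial_1\Delta\psi=-\eps(\omega_0+2p_\psi)+O(\eps^2)$. Thus $\partial_s\av{\tilde x}=-\eps(\frac34+\beta_0)+O(\eps^2)$, and
\[
\partial_s\av{R^2}=2\eps\,\partial_s\av{\tilde x}+\tfrac12\eps^2+O(\eps^3)=-\eps^2(1+2\beta_0)+O(\eps^3).
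\]
The terms of order $\eps^2$ in \eqref{well} add up to $\eps^2\beta_0\omega_0^2(1+2\beta_0-4\beta_0)$, as claimed.
\end{proof}

\begin{prop}\label{prop-D}
For a suitable $S_2$,
\begin{equation}\label{Dexp}
\tD=\tD_0+\tfrac12\mu+o(1)\,(\sigma+s^2+\tau^2)\quad\text{uniformly on }\overline\Omega\times[0,1].
\end{equation}
In particular, $\tD>0$ for small $\tau$.
\end{prop}

\begin{proof}
Write $\tD=\tD_0+\eps\tD_1(w,\sigma)+\eps^2\tD_2+\nu\tD_3$, with $\tD_2$ and $\tD_3$ smooth in all variables. By \eqref{parity}, $\tD_1$ is odd in $w$. The contribution of $S_2$ to $\tD_1$ is $-h\,\partial_\theta S_2$. Since $h(0,0)=\omega_0\ne0$, we can choose $S_2$ so that $\nabla_w\tD_1(0,0)=0$. Then $|\tD_1|\le C|w|(s+\sigma)$. By Lemma \ref{lem-axis},
\[
|\tD-\tD_0-\tfrac12\mu|\le C\big(\tau\sigma+\tau|w|^3+\tau^2|w|\big)+o(\tau^2).
\]
Young's inequality bounds both $\tau|w|^3$ and $\tau^2|w|$ by $\sqrt\tau\,(s^2+\tau^2)$. This proves \eqref{Dexp}. Positivity follows from Lemma \ref{lem-D0} and \eqref{mu}.
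\end{proof}

\subsection{The strict energy principle}

\begin{prop}\label{prop-EP}
For small $\tau$, the inequality \eqref{EP} holds.
\end{prop}

\begin{proof}
Let $\xi$ be a displacement. We expand $\eta$ and the components \eqref{components} of $Q$ in the modes $e^{i(m\theta+kz)}$, and divide all integrals over $\Omega$ by $2\pi^2L$. With the notation \eqref{norm0}, put
\[
N_{mk}^2=\int_0^1\big(|Q_{mk}|_0^2+(s+\tau^2)|\eta_{mk}|^2\big)ds,\qquad N_k^2=\sum_mN_{mk}^2,\qquad N^2=\sum_kN_k^2 .
\]
We shall show that the right side of \eqref{dW} is at least $cN^2$. Below, $h_\sigma$ and $h_s$ are evaluated on the diagonal, and a prime means $d/ds$.

{\bf Step 1: the positive terms.} By smoothness in the parameters,
\[
H_\sigma=h_\sigma\partial_\theta+v+O(\tau\sqrt s)\quad\text{on }\sigma=s,
\]
where $v=O(\tau)$ is a vector with constant components in the coordinates $(w_1,w_2,z)$. The metric is Euclidean in these coordinates up to $O(\eps)$. Let $P$ have the components $(Q^s-\eta v^s,\ Q^\theta-\eta h_\sigma-\eta v^\theta,\ Q^z-\eta v^z)$, where $v=v^s\partial_s+v^\theta\partial_\theta+v^z\partial_z$. By \eqref{Dexp} and Parseval's identity, the first two terms of \eqref{dW} add up to $\sum\Lambda_{mk}+o(N^2)$, where
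\[
\Lambda_{mk}=\int_0^1\big(|P_{mk}|_0^2+(sh_\sigma h_s+\mu)|\eta_{mk}|^2\big)ds .
\]
By Lemma \ref{lem-D0} and \eqref{mu}, $\sum\Lambda_{mk}$ is comparable to $N^2$. The components $v^s$ and $v^\theta$ couple the mode $m$ only to the modes $m\pm1$.

{\bf Step 2: the helicity term.} As a $1$-form, $\xi\times B=\frac12[Y\,ds+\eta(B^zd\theta-B^\theta dz)]$ for some function $Y$. In a single mode, with $G_m=mB^\theta+kB^z$,
\[
Q^s=-iG_m\eta,\qquad Q^\theta=(B^\theta\eta)'+ikY,\qquad Q^z=(B^z\eta)'-imY .
\]
The last term of \eqref{dW} is $-\sum\cN_{mk}$, where
\[
\cN_{mk}=\frac12\int_0^1K(s,s)\,\operatorname{Re}\big[\bar YQ^s+\bar\eta(B^zQ^\theta-B^\theta Q^z)\big]ds .
\]
The real part in the integrand equals
\[
2\operatorname{Re}\big[\bar\eta(B^zQ^\theta-B^\theta Q^z)\big]-\big(B^z(B^\theta)'-B^\theta(B^z)'\big)|\eta|^2 .
\]
If $m=0$, then $B^z\eta=\int_0^sQ^z$, so $|\eta|\le C\sqrt s\,N_{0k}/b$. Since $K=O(1/b)$, we get $\cN_{0k}=o(N_{0k}^2)$.

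If $m\ne0$, put $\Gamma=G_m/m$ and $U=\Gamma\eta$. Then
\[
Q^s=-imU,\qquad Q^\theta=U'-\frac km\,Q^z,
\]
and the real part becomes $(B^z\Gamma|\eta|^2)'-2\operatorname{Re}(\bar UQ^z)$. Integrating by parts and using $\kappa_0(s,s)=2(\omega+sh_s)$, we obtain
\[
\cN_{mk}=\mathfrak n[\eta_{mk}]+o(N_{mk}^2),\qquad\mathfrak n[\eta]=-\int_0^1(\omega+sh_s)'\,\Gamma|\eta|^2ds .
\]
In particular $|\mathfrak n[\eta_{mk}]|\le C\int|U||\eta|\le CN_{mk}^2/|m|$. If $|k/m|>b^{-1/2}$, then $|\Gamma|\ge\frac12b^{1/2}$ and $\mathfrak n[\eta_{mk}]=o(N_{mk}^2)$. So, with a large $M$ to be fixed later, we are left with the modes
\begin{equation}\label{low}
1\le|m|\le M,\qquad|k/m|\le b^{-1/2}.
\end{equation}
For these, $Q^\theta=U'+o(1)Q^z$, and $\Gamma'-\omega'=o(1)$ in $C^1$.

{\bf Step 3: an inequality for one mode.} For $\eta\in C_c^\infty(0,1)$ and $U=\Gamma\eta$, put
\[
\ell[\eta]=\int_0^1\Big(\frac{m^2|U|^2}{4s}+s|U'-h_\sigma\eta|^2+sh_\sigma h_s|\eta|^2\Big)ds .
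\]
We claim that there is $c_1\in(0,1)$, independent of $M$, such that for the modes \eqref{low}
\begin{equation}\label{onemode}
\mathfrak n[\eta]\le(1-c_1)\,\ell[\eta].
\end{equation}
Use $h_s+h_\sigma=\omega'$ and $2\operatorname{Re}(U'\bar\eta)=(\Gamma|\eta|^2)'+\Gamma'|\eta|^2$. Two integrations by parts give
\begin{align*}
\ell-\mathfrak n&=\int_0^1\Big(s|U'|^2+\frac{m^2|U|^2}{4s}+(s\Gamma)''\,\Gamma|\eta|^2\Big)ds+o(\ell)\\
&=\int_0^1\Gamma^2\Big(s^2\Big|\Big(\frac\eta{\sqrt s}\Big)'\Big|^2+\frac{m^2-1}{4s}|\eta|^2\Big)ds+o(\ell).
\end{align*}
The last integral is at least $c\int|U|^2/s$. This is clear for $|m|\ge2$. For $|m|=1$ we use the hypothesis on the safety factor. Either $k=0$ and $\Gamma=\omega+o(1)$, or $|k|b\ge b/L\ge q_*\max\omega$. In both cases $\max|\Gamma|\le C\min|\Gamma|$, and Hardy's inequality $\int s^2|f'|^2\ge\frac14\int|f|^2$ gives the bound.

On the other hand, $|\mathfrak n|\le\frac12\ell+C\int|U|^2/s$ by the Cauchy--Schwarz inequality. Thus $\ell-\mathfrak n$ is bounded below both by $c\int|U|^2/s-o(\ell)$ and by $\frac12\ell-C\int|U|^2/s$. A convex combination of these bounds proves \eqref{onemode}.

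{\bf Step 4: the coupling of modes.} For fixed $M$ and the modes \eqref{low}, we claim that
\begin{equation}\label{coupled}
\mathfrak n[\eta_{mk}]\le(1-c_1)\Lambda_{mk}+o(N_k^2).
\end{equation}
Without $v^s$ and $v^\theta$ we would have $\ell[\eta_{mk}]\le\Lambda_{mk}+o(N_k^2)$. These components change $P_{mk}$ by at most $C\tau(|\eta_{m-1,k}|+|\eta_{m+1,k}|)$, and it is this term that we must control. Note that $G_{m\pm1}=G_m\pm B^\theta$, and that these three functions have derivatives bounded in terms of $M$. So there is $s_M>0$ such that one of two cases occurs.

In the first case, $|G_m(0)|\le\omega_0/3$ and $|G_{m\pm1}|\ge\omega_0/3$ on $[0,s_M]$. Then $Q^s=-iG\eta$ gives $\|\eta_{m\pm1,k}\|_{L^2(0,1)}\le C_MN_k$. The coupling term is $o(N_k)$ in norm, and \eqref{coupled} follows from \eqref{onemode}.

In the second case, $|G_m|\ge\omega_0/6$ on $[0,s_M]$. Take a cutoff $0\le\zeta\le1$ with $\zeta=0$ for $s\le\tau$, $\zeta=1$ for $s\ge\sqrt\tau$, and $|s\zeta'|\le C/|\log\tau|$. On its support $\tau\le\sqrt{\tau s}$, so there the coupling term is $O(\sqrt\tau N_k)$ in norm. Also $\int s|\zeta'U|^2=o(1)\int|U|^2/s$. Hence $\ell[\zeta\eta_{mk}]\le\Lambda_{mk}+o(N_k^2)$. Finally,
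\[
\big|\mathfrak n[\eta_{mk}]-\mathfrak n[\zeta\eta_{mk}]\big|\le C\int_0^{\sqrt\tau}\frac{|U|^2}{|\Gamma|}\,ds=o(N_k^2).
\]
So \eqref{coupled} follows from \eqref{onemode} applied to $\zeta\eta_{mk}$.

For each $k$ there are at most $2M$ modes of type \eqref{low}. Summing over all modes, we find that the right side of \eqref{dW} is at least
\[
c_1\sum\Lambda_{mk}-\Big(\frac CM+o(1)\Big)N^2 .
\]
Choose first $M$ large and then $\tau$ small.
\end{proof}

Theorem \ref{thm-tok} and part 2) of Theorem \ref{thm-pinch} now follow from Theorem \ref{thm-general} and Propositions \ref{prop-D} and \ref{prop-EP}.

\section{Appendix: The kernel in the cylindrical limit}

\begin{lem}\label{lem-kernel}
Let $\omega\in C^\infty([0,1])$ with $\omega'<0$. There is a smooth symmetric function $\Theta(s,\sigma)$ on $[0,1]^2$ such that
\[
h=\partial_\sigma(\sigma\Theta),\qquad y=h-\omega(s),\qquad T=-\tfrac12y-sh_s
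\]
satisfy
\begin{equation}\label{goal}
y(s,s)=0,\qquad\frac y{s-\sigma}\ge c,\qquad T\ge c(\sigma+s^2).
\end{equation}
In particular, $\partial_s(sh)=\partial_s\partial_\sigma(s\sigma\Theta)$ is symmetric.
\end{lem}

\begin{proof}
Let $\bar\omega(s)=\int_0^1t\,\omega(ts)\,dt$, so that $2\bar\omega+s\bar\omega'=\omega$ and $\bar\omega'<0$. For symmetric $\Theta$, the condition $y(s,s)=0$ follows from
\begin{equation}\label{diag}
\Theta(s,s)=2\bar\omega(s).
\end{equation}
We glue two functions with this property. Put $a_1=-\omega'(0)>0$ and $\varsigma=s+\sigma$.

{\bf 1. A smooth function which works near the origin and the diagonal.} Let
\[
\Theta_1=\bar\omega(s)+\bar\omega(\sigma)-C_1(s-\sigma)^2\zeta(\varsigma),
\]
where $0\le\zeta\le1$ equals $1$ near $0$. Near the origin,
\[
\frac{y_1}{s-\sigma}=\frac{2a_1}3+O(\varsigma),\qquad T_1=\frac{a_1\sigma}3+O(s^2+\sigma^2)+C_1\Big(\frac52s^2-6s\sigma+\frac32\sigma^2\Big),
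\]
where the error in $T_1$ does not depend on $C_1$. Fix $C_1$ so large that \eqref{goal} holds near the origin. Next take the support of $\zeta$ so small that
\[
T_1(s,s)=-s\bar\omega'(s)-2C_1s^2\zeta(2s)\ge cs .
\]
Then on the whole square $T_1\ge c\varsigma-C|s-\sigma|$ and $|y_1|\le C|s-\sigma|$.

{\bf 2. A function which works away from the diagonal.} Let
\[
\Theta_2=\frac1{s\sigma}\int_0^s\!\!\int_0^\sigma\omega(\max(t,t'))\,dt'\,dt .
\]
For $\sigma\le s$ this equals $s^{-1}\big(2\sigma\bar\omega(\sigma)+\int_\sigma^s\omega\big)$. It satisfies \eqref{diag} and is $C^2$ away from the origin. A direct computation gives
\[
y_2=\omega(\sigma)-\omega(s)\ \ (s\le\sigma),\qquad y_2=-\frac1s\int_\sigma^st\,\omega'(t)\,dt\ \ (s\ge\sigma),\qquad T_2=\tfrac12|y_2| .
\]
Thus $y_2/(s-\sigma)\ge c$ and $T_2\ge c|s-\sigma|$.

By Taylor's formula for $\omega$, the difference $d=\Theta_2-\Theta_1$ satisfies
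\[
d=-\frac{a_1(s-\sigma)^2}{6\max(s,\sigma)}+O\big((s-\sigma)^2\big),\qquad|\nabla d|\le C .
\]
Fix $\varsigma_0>0$ so small that, for $\varsigma\le\varsigma_0$, we have $d\le0$ and $\Theta_1$ satisfies \eqref{goal}.

{\bf 3. Gluing.} By the bounds in the first two parts, there is a small $\vartheta_0>0$ such that $\vartheta_0\Theta_1+(1-\vartheta_0)\Theta_2$ satisfies \eqref{goal}. Given $\delta>0$, choose a smooth nondecreasing function $\vartheta(\varsigma)$ which vanishes near $0$, equals $1-\vartheta_0$ for $\varsigma\ge\varsigma_0$, and satisfies $\varsigma|\vartheta'|+\varsigma^2|\vartheta''|\le\delta$. A slowly varying function of $\log\varsigma$ will do. For $\Theta=\Theta_1+\vartheta d$ we compute
\begin{align*}
y&=(1-\vartheta)y_1+\vartheta y_2+\sigma\vartheta'd,\\
T&=(1-\vartheta)T_1+\vartheta T_2-s\vartheta'd-\sigma\Big[\tfrac12\vartheta'd+s\vartheta'(d_s+d_\sigma)+s\vartheta''d\Big].
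\end{align*}
Here $|\sigma\vartheta'd|\le C\delta|s-\sigma|$, the term $-s\vartheta'd$ is nonnegative, and the bracket is $O(\delta)$. Since $1-\vartheta\ge\vartheta_0$, \eqref{goal} holds for small $\delta$.

This $\Theta$ is $C^2$, and it is smooth near the origin. Approximate it in $C^2$ by smooth symmetric functions which agree with it near the origin. Restore \eqref{diag} by adding a function of $\varsigma$, which is small in $C^2$ and vanishes near $0$. Away from the origin the inequalities in \eqref{goal} are stable under such changes.
\end{proof}

\end{document}
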